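\documentclass[12pt,oneside]{article}
\usepackage{amsmath,amssymb,amsthm,amscd,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\GR}{\mathcal{G}_R}
\newcommand{\syn}{\mathrm{syn}}
\newcommand{\Nyg}{\mathrm{Nyg}}
\newcommand{\pris}{\mathrm{pris}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\HT}{\mathrm{HT}}
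\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\lis}{\mathrm{lis}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Relative torsion $F$-gauges and smooth projective families in arbitrary weight and ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $R$ be a $p$-complete quasisyntomic ring such that $R/pR$ is $F$-finite. We show that every perfect prismatic $F$-gauge over $R$ killed by a power of $p$ is obtained from the cohomology of smooth projective $R$-schemes by finitely many twists, shifts, cones and direct summands. We prove the same over suitable non-complete rings, such as number rings localized at an odd prime $p$. We also show that every $p$-power torsion representation of $\pi_1^{\text{\'et}}(\Spec R[\frac1p])$ is a quotient of a lattice in the cohomology of a smooth projective $R$-scheme. In particular, over a smooth base, all such representations are quotients of crystalline lattices.
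\end{abstract}

\section{Introduction}\label{sec:1}

Let $K$ be a complete discretely valued field of characteristic $0$ with perfect residue field of characteristic $p$, and let $e$ be its absolute ramification index. Let $R$ be a relative base ring over $\cO_K$ as in \cite{LM}, for instance $\cO_K\langle t_1^{\pm1},\ldots,t_m^{\pm1}\rangle$, and put $\GR=\pi_1^{\text{\'et}}(\Spec R[\frac1p])$. Extending a theorem of Kisin \cite{Kis}, Liu and Moon proved the following.

\begin{thm}[\cite{LM}]\label{thm:LM}
Assume $p>2$ and $e<p-1$. Every lattice in a crystalline representation of $\GR$ with Hodge--Tate weights in $[0,1]$ is the Tate module of a $p$-divisible group over $R$.
\end{thm}

\noindent We ask to what extent the objects of relative integral $p$-adic Hodge theory come from geometry over $R$ when neither the weights nor the ramification are restricted.

The objects themselves are now well understood. Crystalline lattices were described in prismatic terms by Bhatt--Scholze \cite{BS23}, Du--Liu--Moon--Shimizu \cite{DLMS} and Guo--Reinecke \cite{GR}. They embed in the category of prismatic $F$-gauges of Drinfeld and Bhatt--Lurie \cite{Dri,Bha}; see \cite{GL,Pen}. In weights $[0,1]$, the $F$-gauges of the appropriate Tor amplitude classify $p$-divisible groups and finite flat group schemes \cite{ALB,GM,MM}. In higher weights, the natural geometric source of $F$-gauges is the relative cohomology $\cH(Y)$ of a smooth projective $R$-scheme $Y$.

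Not every $F$-gauge can be built from the $\cH(Y)$. Over $\Z_p$, an unramified character with transcendental Frobenius eigenvalue is already excluded by \cite{KM}. Our main result is that modulo powers of $p$ there is no obstruction at all.

\begin{thm}\label{thm:main}
Let $R$ be a ring satisfying the conditions \emph{(R1)--(R3)} of Section \ref{sec:2.1}. Every perfect $F$-gauge over $R$ killed by a power of $p$ belongs to the thick subcategory generated by the $\cH(Y)\{i\}$, where $Y$ is smooth and projective over $R$ and $i\in\Z$.
\end{thm}

The conditions hold, for any $p$, for all $p$-complete quasisyntomic rings with $R/pR$ $F$-finite. This includes the rings of \cite{LM} with arbitrary $e$, semistable rings, and smooth algebras in characteristic $p$. For $p>2$ they also hold for $\cO_F\otimes\Z_{(p)}$, where $F$ is a number field. In that case an $F$-gauge is a complex of global Galois representations together with $F$-gauges at the places above $p$, and the theorem is a torsion analogue of the Fontaine--Mazur conjecture, with good reduction at $p$. Note that cones are taken along morphisms of $F$-gauges. We do not claim that these morphisms are given by algebraic cycles, or that a torsion $F$-gauge is a summand of a single $\cH(Y)$.

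For representations, one variety is enough.

\begin{thm}\label{thm:lift}
Let $R$ be any ring such that $p$ lies in its Jacobson radical and $\Spec R[\frac1p]$ is connected, and let $\bar s$ be a geometric point of $\Spec R[\frac1p]$. Let $V$ be a finite abelian $p$-group with a continuous action of $\GR$. Then there is a smooth projective $R$-scheme $Y$ such that $V$ is a quotient of a finitely generated $\GR$-stable $\Z_p$-submodule of $H^*_{\text{\'et}}(Y_{\bar s},\Q_p)$.
\end{thm}

\begin{cor}\label{cor:cris}
Let $R$ be the $p$-adic completion of a smooth $\cO_K$-algebra, and assume that $R$ is a domain. Every finite $p$-power torsion representation of $\GR$ is a quotient of a lattice in a crystalline representation of $\GR$.
\end{cor}

For $R=\cO_K$, lifts of this kind were asked about by Caruso--Liu \cite{CL}. For $K/\Q_p$ finite, they were constructed by Gao--Liu \cite{GaL}, and Emerton--Gee \cite{EG} lifted mod $p$ representations without increasing the rank. Both proofs start from the fact that the absolutely irreducible mod $p$ representations of a local Galois group are induced from characters. This has no analogue for $\GR$ in positive relative dimension. As in \cite{GaL}, our lifts usually have larger rank than $V$.

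The proof of Theorem \ref{thm:main} has three steps. First, inverting the class $v_1$ on mod $p$ $F$-gauges amounts to taking the \'etale realization (Section \ref{sec:2}); for constant coefficients this goes back to \cite[\S8.5]{BL}. Second, modulo $v_1$ all $F$-gauges are generated by the powers of one supersingular elliptic curve (Section \ref{sec:3}). Third, every finite \'etale cover of $\Spec R[\frac1p]$, however wildly ramified along $p=0$, is dominated by part of the fixed locus of a $p$-group acting on a smooth projective $R$-scheme (Section \ref{sec:4}). The model for this construction is the hypersurface
\[
\sum_{g\in P}w_g+f\Big(\prod_{g\in P}w_g\Big)=0,
\]
where $P$ is a $p$-group of order $q$ permuting the variables. The linear term makes it smooth along $w=0$, even modulo $p$. Its fixed points satisfy $f(w^q)=-qw$, so for large $q$ they give very good approximations to the roots of $f$. The classical localization argument of Smith theory then finds the fixed locus in mod $p$ cohomology; see \cite{IZ} for Smith theory in the \'etale setting.

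\subsection{Notations}
Derived categories are stable $\infty$-categories. A subcategory is \emph{thick} if it is full and closed under shifts, cones and direct summands. Stacks are fpqc sheaves on $p$-nilpotent animated rings, as in \cite[\S6]{GM}, and fiber products of stacks are derived. For a stack $\mathcal X$, we write $D(\mathcal X)$ for its quasi-coherent derived category and $\mathcal X_1=\mathcal X\otimes\F_p$. The divided power hulls of $\G_a$ and $\G_m$ at the identity are $\G_a^\sharp$ and $\G_m^\sharp$. We write $D_\lis$ for the category of bounded \'etale complexes with lisse cohomology sheaves.

\section{$F$-gauges and the \'etale realization}\label{sec:2}

\subsection{Base ring and syntomification}\label{sec:2.1}

Let $R$ be a ring with $p$-adic completion $\widehat R$. Put $X=\Spf\widehat R$ and $S=\Spec R[\frac1p]$. We consider the following conditions.
\begin{enumerate}[label=(R\arabic*)]
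\item $p$ lies in the Jacobson radical of $R$.
\item $R$ has bounded $p$-power torsion, $\widehat R$ is quasisyntomic in the sense of \cite{BMS}, and $R/pR$ is $F$-finite, that is, finitely generated over its subring of $p$-th powers.
\item If $p=2$, then $-1$ is a sum of squares in $R[\frac12]$.
\end{enumerate}
By (R1), $R$ is a $\Z_{(p)}$-algebra. Both (R1) and (R3) are automatic when $R$ is $p$-complete. We assume all three conditions in Sections \ref{sec:2}, \ref{sec:3} and \ref{sec:5}.

Choose $x_1,\ldots,x_n\in R$ generating $R/pR$ over its $p$-th powers. Let $C_0$ be the $p$-adic completion of $\Z_p[p^{1/p^\infty}]$, and put
\begin{equation}\label{eq:cover}
C=\widehat R\,\widehat\otimes_{\Z_p\langle x_1,\ldots,x_n\rangle}C_0\langle x_1^{1/p^\infty},\ldots,x_n^{1/p^\infty}\rangle .
\end{equation}
Then $\widehat R\to C$ is a quasisyntomic cover and $C/pC$ is semiperfect. Hence all terms of the \v Cech nerve $C^\bullet$ are quasiregular semiperfectoid.

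We use the prismatization $X^\pris$, its filtered version $X^\Nyg$, and the syntomification $X^\syn$, with its Breuil--Kisin twists $\cO\{i\}$. Here are the facts that we need.

\begin{enumerate}[label=(F\arabic*)]
\item (\cite[\S5.3, \S6.1]{Bha}) The stack $X^\syn$ is obtained by identifying two disjoint open substacks $j_\dR,j_\HT:X^\pris\to X^\Nyg$. The first is the locus where a section $t$ of a line bundle is invertible. The map $X^\Nyg\to X^\syn$ is an \'etale cover, and $j:X^\pris\to X^\syn$ is a quasi-compact open immersion. All these maps are base changes of those for $\Z_p$. For $\cF\in D(X^\syn)$ there is a fiber sequence
\[
\RG(X^\syn,\cF)\to\RG(X^\Nyg,\cF)\xrightarrow{j_\HT^*-j_\dR^*}\RG(X^\pris,\cF).
\]

\item (\cite[Definitions 5.3.1 and 5.3.10]{Bha}) A point of $\Z_p^\Nyg$ gives a diagram of modules over the Witt scheme $W$, with exact rows,
\[
\begin{CD}
0@>>>\mathbf V(L)^\sharp@>>>M@>>>F_*M'@>>>0\\
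@.@VVV@VVV@VVV\\
0@>>>\G_a^\sharp@>>>W@>>>F_*W@>>>0.
\end{CD}
\]
Here $L$ is a line bundle and $M'\to W$ is a Cartier--Witt divisor. The fiber of $X^\Nyg$ over this point parametrizes ring maps $\widehat R\to W/M$. In particular, $(-)^\Nyg$ commutes with derived fiber products.

\item (\cite[\S5.5]{Bha}, \cite[\S6.11--6.12]{GM}) For a quasiregular semiperfectoid ring $C'$, the stack $C'^{\,\Nyg}$ is the $(p,I)$-completed Rees stack of the Nygaard filtration on the initial prism of $C'$, where $I$ is the prismatic ideal. The Rees algebra is discrete. Covers obtained by adjoining $p$-power roots, as in (\ref{eq:cover}), give flat covers on applying $(-)^\Nyg$. For $C_0$, the Rees algebra is $A_{\inf}(C_0)[u,t]/(ut-\xi)$, with $I=(\varphi(\xi))$.

\item (\cite[\S6.2]{Bha}) There is a section $v_1$ of $\cO\{p-1\}$ on $(\Z_p^\syn)_1$. Its pullback to $(C_0^\Nyg)_1$ is $u^pt$, up to a unit. Thus $v_1$ is nilpotent on every affine scheme over $(\Z_p^\syn)_1$.

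\item (\cite[\S3.4--3.5]{BL}) The locus $p=v_1=0$ in $\Z_p^\pris$ is $B\G_m^\sharp$ over $\F_p$. A quasi-coherent sheaf on it is a vector space with an operator $\Theta$ such that $\Theta^p-\Theta$ is locally nilpotent. Its cohomology is the fiber of $\Theta$, and twisting by $\cO\{i\}$ replaces $\Theta$ by $\Theta+i$.

\item (\cite[Proposition 5.3.7, \S6.5]{Bha}) The locus $p=t=0$ in $\Z_p^\Nyg$ is $\G_a^\dR/\G_m$ over $\F_p$. A quasi-coherent sheaf on it is a graded $\F_p[x]$-module $\bigoplus V_i$ with a locally nilpotent connection $\partial$ of degree $-1$. Its cohomology is the fiber of $\partial:V_0\to V_{-1}$, and the twists by the $\cO\{i\}$ are the shifts of the grading.

\item (\cite[\S2.5, \S5.3]{Bha}) Every geometric point of $\Z_p^\pris$ factors through the de Rham point $\Spec\F_p\to\Z_p^\pris$. Every other geometric point of $\Z_p^\syn$ factors through the Hodge point. If $Y/\Z_p$ is smooth with special fiber $Y_0$, the fibers of $Y^\syn$ at these two points are the de Rham stack of $Y_0/\F_p$ and the classifying stack $BT_{Y_0}^\sharp$ over $Y_0$. They compute the de Rham and the Hodge cohomology of $Y_0$.
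\end{enumerate}

\subsection{\'Etale realization}\label{sec:2.2}

A perfect complex on $X^\syn$ restricts to a prismatic $F$-crystal. Inverting $I$ and completing at $p$ gives a Laurent $F$-crystal. Laurent $F$-crystals in perfect complexes are equivalent to lisse complexes on the generic fiber of $X$ \cite[Corollary 3.7]{BS23}, and these are the same as lisse complexes on $\Spec\widehat R[\frac1p]$ (see \cite[\S3.2]{Hub} and \cite[\S6]{BM}). This defines a symmetric monoidal exact functor
\[
T:\mathrm{Perf}(X^\syn)\to D_\lis(\Spec\widehat R[\tfrac1p],\Z_p)
\]
with $T(\cO\{1\})=\Z_p(1)$, and likewise modulo $p$; see \cite[\S6.3]{Bha}.

\begin{defn}
A \emph{perfect $F$-gauge over $R$} consists of a perfect complex $\cE$ on $X^\syn$, an object $\mathbb L\in D_\lis(S,\Z_p)$, and an isomorphism $T(\cE)\cong\mathbb L|_{\widehat R[1/p]}$. We write $\mathcal P$ for the category defined in the same way from $X_1^\syn$ and $\F_p$. The functor that sends such a triple to $\mathbb L$ is again denoted by $T$.
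\end{defn}

\noindent When $R$ is $p$-complete, this is the usual notion. The gluing is the one used for the syntomic cohomology of schemes in \cite[\S8.4]{BL}.

Let $f:Y\to\Spec R$ be smooth and projective. Then $\mathrm Rf^\syn_*\cO$ is perfect, commutes with base change, and satisfies the K\"unneth formula. Its \'etale realization is $\mathrm Rf_*\Z_p$. For these facts see \cite{GL,MM}, \cite[\S6]{GR} and \cite[\S2.5]{MY}. We obtain a perfect $F$-gauge $\cH(Y)$ over $R$, and we write $\cH_1(Y)\in\mathcal P$ for its reduction modulo $p$. Over $\widehat R$, every $Y$ used in this paper is a base change of a smooth projective scheme over some $\Z_p\langle a_1,\ldots,a_m\rangle$. So the proofs need these facts only over such smooth bases.

The class $T(v_1)$ generates $H^0(\Q_p,\F_p(p-1))=H^0(\Q,\F_p(p-1))$. Hence $v_1$ defines a morphism in $\mathcal P$ which $T$ sends to an isomorphism. Put
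\[
\kappa=\mathrm{cone}\big(v_1:\cO\{1-p\}\to\cO\big),\qquad\text{so that}\qquad\kappa^\vee\cong\kappa\{p-1\}[-1].
\]
We use the same symbol on any stack over $(\Z_p^\syn)_1$.

\begin{prop}\label{prop:v1}
For $\cE,\cF\in\mathcal P$, the functor $T$ induces an isomorphism
\[
\varinjlim_m\RHom(\cE,\cF\{m(p-1)\})\cong\RHom(T\cE,T\cF),
\]
where the transition maps are given by $v_1$.
\end{prop}

\begin{proof}
By duality we may take $\cE=\cO$. Mapping complexes in $\mathcal P$ are fiber products of a syntomic term and two \'etale terms, and $v_1$ is invertible on the \'etale terms. So we may assume $R=\widehat R$.

We first replace $R$ by a term $C'$ of $C^\bullet$, viewed as a $C_0$-algebra, and trivialize the Breuil--Kisin twist of $A_{\inf}(C_0)$. Put $M^i=\RG(C'^{\,\Nyg},\cF\{i\})$ and $M=\RG(C'^{\,\pris},\cF)$. The $M^i$ are $\xi$-complete and form a graded module over the Rees algebra modulo $p$. This graded module is perfect modulo $\xi$. By the derived Nakayama lemma, $t:M^i\to M^{i-1}$ is therefore an isomorphism for $i\ll0$, and $j_\dR^*$ identifies the stable value with $M$.

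Since $ut=\xi$, inverting $v_1=u^pt$ is the same as inverting $t$ and $\xi$. Thus $\varinjlim_m M^{m(p-1)}$, the degree zero part of the localized graded module, is identified by $j_\dR^*$ with $M[\frac1\xi]$. On $M$ the transition maps are multiplication by $\xi^p$, so their colimit is also $M[\frac1\xi]$. Under these identifications $j_\HT^*$ is, by construction, the Frobenius $\varphi$ of the Laurent $F$-crystal attached to $\cF$. By (F1),
\[
\varinjlim_m\RG(C'^{\,\syn},\cF\{m(p-1)\})=\mathrm{fib}\big(M[\tfrac1\xi]\xrightarrow{\varphi-1}M[\tfrac1\xi]\big)=\RG(C'[\tfrac1p],T\cF).
\]

Now take the totalization over $C^\bullet$. Syntomic cohomology descends by (F3), and the right side descends by $p$-complete arc descent \cite[\S6]{BM}. It remains to exchange the colimit and the totalization. Modulo $\xi$, the graded modules over the $C^k$ are base changes of one perfect graded module over $C$. The Rees algebras are discrete, so these modules have a common lower cohomological bound. By completeness, the complexes $M^i$ have a lower bound independent of $i$ and $k$. Filtered colimits commute with totalizations of uniformly bounded below complexes, and the assertion follows.
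\end{proof}

\section{$F$-gauges modulo $v_1$}\label{sec:3}

Fix an elliptic curve $E$ over $\Z_{(p)}$ whose special fiber $E_0$ is supersingular. In this section we prove the following.

\begin{thm}\label{thm:gen}
The objects $\cH_1(E^m)\otimes\kappa\{i\}$, for $m\ge0$ and $i\in\Z$, are compact generators of $D(X_1^\syn)$.
\end{thm}

\subsection{Reduction to $\Z_p$}

Call a morphism of stacks $\pi:\mathcal Y\to\mathcal X$ \emph{$0$-affine} if, for every $\Spec A\to\mathcal X$, the functor $\RG:D(\mathcal Y_A)\to D(A)$ is conservative and commutes with colimits. Such a functor commutes with $-\otimes_AA'$ for every $A$-algebra $A'$. Hence $\pi_*$ satisfies base change, is conservative, and commutes with colimits.

It follows that $0$-affine morphisms are stable under composition and base change. By flat descent, the property is fpqc local on the target. It may also be tested after replacing $A$ by its derived quotient by a nilpotent element $x$, because the cone of $x$ is a conservative functor that commutes with colimits and with $\RG$.

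Affine morphisms are $0$-affine. So is the structure map of $B\G_a^\sharp$: an object of $D(B\G_a^\sharp)$ is a complex with an operator that is locally nilpotent on cohomology, and $\RG$ is the fiber of that operator \cite[\S2.4]{Bha}.

The next lemma is close to the affineness results of \cite[\S7]{BL2} and \cite{Sah}.

\begin{lem}\label{lem:affine}
The morphism $X^\syn\to\Z_p^\syn$ is $0$-affine.
\end{lem}

\begin{proof}
By (F1), it suffices to treat the two maps
\[
X^\Nyg\to\Z_p\langle x_1,\ldots,x_n\rangle^\Nyg\to\Z_p^\Nyg .
\]
By (F2) and (F3), the first becomes $C^\Nyg\to C_0\langle x_1^{1/p^\infty},\ldots,x_n^{1/p^\infty}\rangle^\Nyg$ on a flat cover of its target. This comes from a map of Rees algebras, both completed at $(p,\xi)$, so it is affine.

The second map is the $n$-fold fiber product of $W/M$. By (F2), $W/M\to W/M'$ is a torsor under $\G_a^\sharp/\mathbf V(L)^\sharp$. The latter stack is affine over $B\mathbf V(L)^\sharp$, so the torsor is $0$-affine. For $W/M'$, we may kill the zeroth Witt component of a local equation of $M'$, since it is nilpotent. Then $M'\to W$ is fpqc locally multiplication by $V(1)$ on $W$ \cite[\S3.4]{BL}. This map has kernel $\G_a^\sharp$ and cokernel $\G_a$. So $W/M'$ is a $\G_a^\sharp$-gerbe over the affine line, and is $0$-affine over the base.
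\end{proof}

A functor whose right adjoint is conservative and preserves colimits sends compact generators to compact generators. So we only need to prove Theorem \ref{thm:gen} for $R=\Z_p$.

\subsection{A supersingular elliptic curve}

Let $\mathcal C_E\subset\mathrm{Perf}((\Z_p^\syn)_1)$ be the thick subcategory generated by the $\cH_1(E^m)\{i\}$. It is closed under tensor products. We first find an object of it supported exactly at the Hodge point.

\begin{lem}\label{lem:koszul}
There is a vector bundle on $(\Z_p^\syn)_1$ with a section which vanishes at the Hodge point and not at the de Rham point, and whose Koszul complex $\cK$ satisfies $\cK^\vee\in\mathcal C_E$.
\end{lem}

\begin{proof}
The unit and the first Chern class of the origin define a map $\cO\oplus\cO\{-1\}[-2]\to\cH(E)$. By (F7), each fiber of its cone is two-dimensional and placed in degree $1$. So the cone is $H[-1]$ for a vector bundle $H$ of rank $2$. The cup product $H\otimes H\to\cO\{-1\}$ is perfect on fibers. It is antisymmetric, hence alternating because $\Z_p^\syn$ is flat over $\Z_p$. Thus $\det H\cong\cO\{-1\}$. From now on, $H$ denotes the reduction modulo $p$. Both $H$ and $(\det H)^{\pm1}$ lie in $\mathcal C_E$.

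We claim that $\mathcal C_E$ contains the bundle associated with $H$ by any finite-dimensional algebraic representation of $\mathrm{GL}_2$ over $\F_p$. The exact sequences
\[
0\to\Sym^{k-2}H\otimes\det H\to\Sym^{k-1}H\otimes H\to\Sym^kH\to0
\]
give this for the symmetric powers. Up to powers of the determinant, the composition factors of $\Sym^k$ are the simple module of highest weight $k$, occurring once, and simple modules of smaller highest weight. Induction on $k$ proves the claim for simple modules, and hence for all modules.

The $p$-th power map on the structure sheaf of $E_1^\syn$ induces a $p$-linear map on its first relative cohomology. This is a section $s$ of $\mathcal Hom(F^*H,H)$, where $F$ is the absolute Frobenius. At the de Rham point, $s$ is the Frobenius of $H^1_\dR(E_0)$, which has rank one.

At the Hodge point, $s$ is induced by the absolute Frobenius of $BT_{E_0}^\sharp$. The Frobenius of $\G_a^\sharp$ is trivial in characteristic $p$. So the Frobenius of $BT_{E_0}^\sharp$ is the composite of the projection to $E_0$, the Frobenius of $E_0$, and the zero section. Hence $s$ factors through the Frobenius of $H^1(E_0,\cO)$, which is zero since $E_0$ is supersingular.

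Finally, the terms of $\cK^\vee$ are exterior powers of $\mathcal Hom(F^*H,H)$. They lie in $\mathcal C_E$ by the claim.
\end{proof}

Let $\fX\subset\Z_p^\Nyg$ be the locus $p=v_1=0$. By (F3) and (F4), it is a classical stack, with a faithfully flat cover by $\Spec C_0^\flat[u,t]/(ut-\xi,u^pt)$ whose \v Cech nerve is affine. So $D(\fX)$ has a left complete standard $t$-structure, and the cohomology of quasi-coherent sheaves commutes with filtered colimits. The open substack $\fX^\circ=\{t\ne0\}$ is described by (F5), and the classical closed substack $\{t=0\}$ by (F6).

\begin{lem}\label{lem:reduced}
\begin{enumerate}[label=\emph{(\roman*)}]
\item The functor $\RG(\fX,-)$ commutes with colimits on $D(\fX)$.
\item Let $\cF$ be an object of $D(\fX^\circ)$, or an object of $D(\fX)$ that vanishes on $\fX^\circ$. If $\RG(\cF\{i\})=0$ for all $i\in\Z$, then $\cF=0$.
\end{enumerate}
\end{lem}

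\begin{proof}
A quasi-coherent sheaf vanishing on $\fX^\circ$ is a filtered union of iterated extensions of sheaves killed by $t$. By (F6), it has no cohomology above degree $1$. If it is nonzero, it has a nonzero subsheaf killed by $t$. That subsheaf has a nonzero homogeneous element killed by $\partial$, so some twist has a nonzero global section. By (F5), sheaves on $\fX^\circ$ have the same two properties: on a nonzero sheaf, $\Theta$ has an eigenvector with eigenvalue in $\F_p$.

The immersion $\fX^\circ\to\fX$ is affine. The map from any quasi-coherent sheaf to the pushforward of its restriction to $\fX^\circ$ has kernel and cokernel vanishing on $\fX^\circ$. So $\fX$ has finite cohomological dimension, and (i) follows from \cite[Proposition 9.1.5.3]{Lur}.

For (ii), let $h^m(\cF)$ be the cohomology sheaves of $\cF$. Left completeness and the vanishing above degree $1$ give exact sequences
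\[
0\to H^1(h^{m-1}(\cF)\{i\})\to H^m(\RG(\cF\{i\}))\to H^0(h^m(\cF)\{i\})\to0 .
\]
So no twist of $h^m(\cF)$ has a nonzero section, and $h^m(\cF)=0$ for all $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gen}]
We may assume $R=\Z_p$. For $\cF\in D((\Z_p^\syn)_1)$, (F1) gives a fiber sequence
\begin{equation}\label{eq:fib}
\RG(\cF\otimes\kappa)\to\RG(\fX,\cF|_\fX)\to\RG(\fX^\circ,\cF|_{\fX^\circ}).
\end{equation}
The last two terms commute with colimits in $\cF$, by Lemma \ref{lem:reduced}(i) and because $\fX^\circ\to\fX$ is affine. So $\kappa^\vee$ is compact, and so is the tensor product of $\kappa$ with any perfect complex.

Suppose that $\cF$ is right orthogonal to the objects in the statement. By Lemma \ref{lem:koszul},
\[
\RG(\cF\otimes\cK\otimes\kappa\{i\})=0\quad\text{and}\quad\RG(\cF\otimes\kappa\{i\})=0\qquad\text{for all }i .
\]
The object $\cF\otimes\cK$ vanishes on $(\Z_p^\pris)_1$. So (\ref{eq:fib}) and Lemma \ref{lem:reduced}(ii) show that it vanishes on $\fX$. Since $v_1$ is locally nilpotent, $\cF\otimes\cK=0$.

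Now $\cK$ is the Koszul complex of a section whose zero set is the complement of the image of $j$. Hence the local cohomology of $\cF$ along that complement vanishes, and $\cF\cong j_*j^*\cF$. The second equation above becomes $\RG(\fX^\circ,\cF\{i\}|_{\fX^\circ})=0$ for all $i$. Lemma \ref{lem:reduced}(ii) and the nilpotence of $v_1$ give $j^*\cF=0$. Thus $\cF=0$.
\end{proof}

\begin{cor}\label{cor:kappa}
For every $\cE\in\mathcal P$, the object $\cE\otimes\kappa$ lies in the thick subcategory of $\mathcal P$ generated by the $\cH_1(E^m)\{i\}$.
\end{cor}

\begin{proof}
The image of $\cE\otimes\kappa$ in $D(X_1^\syn)$ is compact, since $\kappa$ is compact and $\cE$ is dualizable. So it lies in the thick subcategory generated by the objects of Theorem \ref{thm:gen}, by \cite[Lemma 2.2]{Nee}. All objects of that subcategory are killed by $T$. The objects of $\mathcal P$ killed by $T$ form the same category as the perfect complexes on $X_1^\syn$ killed by $T$. Hence the conclusion also holds in $\mathcal P$.
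\end{proof}

\section{Construction of smooth projective families}\label{sec:4}

In this section we assume only (R1). Note that $S$ is then a $\Q$-scheme.

\begin{thm}\label{thm:fixed}
Let $S'\to S$ be finite \'etale. There exist an integer $n\geq1$, an elementary abelian $p$-group $P$ of order $q>1$, and a smooth projective $R$-scheme $Y$ of pure relative dimension $d=n(q-1)$ with an action of $P$, such that the following hold.
\begin{enumerate}[label=\emph{(\roman*)}]
\item The scheme $Z=Y^P\times_RS$ is finite \'etale over $S$, and an open and closed subscheme of $Z$ maps onto $S'$ over $S$.
\item At each geometric point of $Z$, the tangent space of $Y/R$ is the sum of $n$ copies of each nontrivial character of $P$.
\item There is a $P$-equivariant cyclic cover $\rho:Y'\to Y$ of prime degree $\ell\ne p$, with $Y'$ smooth and projective over $R$. It is totally ramified along a relatively ample divisor disjoint from $Y^P$ and \'etale elsewhere, and $P$ acts trivially on $\rho^{-1}(Y^P)$.
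\end{enumerate}
\end{thm}

We begin by putting the equations of a cover of $S'$ into a special form. For a tuple $w=(w_1,\ldots,w_n)$, write $w^q=(w_1^q,\ldots,w_n^q)$.

\begin{lem}\label{lem:equations}
Let $A$ be a finite \'etale $R[\frac1p]$-algebra. There exist $n\ge1$, a power $q>1$ of $p$, a finite $R$-algebra $B$ generated by elements $w_1,\ldots,w_n$, and polynomials $f_i,b_i\in pR[x_1,\ldots,x_n]$ with the following properties. The ring $B[\frac1p]$ is a free $A$-algebra of rank $q^n$, the $w_i$ are nilpotent in $B/pB$, and
\begin{equation}\label{eq:special}
f_i(w^q)+q\,(w_i+b_i(w))=0\qquad(1\le i\le n).
\end{equation}
\end{lem}

\begin{proof}
By \cite[Tag 00U9]{Sta}, we can write $A=R[\frac1p][x_1,\ldots,x_n]/(f_1,\ldots,f_n)$ with $n\geq1$ and with invertible Jacobian matrix. Let $a_i\in A$ be the image of $x_i$. After multiplying the variables by a power of $p$, each $a_i$ satisfies a monic equation whose other coefficients lie in $pR$. After multiplying the $f_i$ by a power of $p$, they come from $pR[x_1,\ldots,x_n]$.

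Let $A_0\subset A$ be the $R$-subalgebra generated by the $a_i$. It is finite over $R$, we have $A_0[\frac1p]=A$, and the $a_i$ are nilpotent in $A_0/pA_0$. Let $J$ be the Jacobian matrix of $(f_i)$ at $a=(a_i)$. Choose $c\ge0$ such that $p^cJ^{-1}$ has entries in $A_0$, and put $q=p^{2c+1}$. The entries $\delta_i$ of $\delta=qJ^{-1}w$ are linear forms in $w$ with coefficients in $p^{c+1}A_0$. Define
\[
B=A_0[w_1,\ldots,w_n]/(w_i^q+\delta_i-a_i)_{1\le i\le n}.
\]
This is free over $A_0$ on the monomials of degree less than $q$ in each variable. Since $w_i^q\equiv a_i\pmod{pB}$, the $w_i$ are nilpotent modulo $p$ and generate $B/pB$ over $R$. By (R1) and Nakayama's lemma, they generate $B$.

Taylor's formula gives
\[
f(w^q)=f(a-\delta)\equiv-J\delta=-qw\pmod{p^{2c+2}B}.
\]
We have $p^{2c+2}=pq$, and every element of $B$ is a polynomial in $w$ over $R$. This proves (\ref{eq:special}).
\end{proof}

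Next we construct the special fiber. Let $P$ be the elementary abelian group of order $q$. It acts on $\mathbb X=\prod_{g\in P}\PP^n$ by permuting the factors, and the fixed scheme is the diagonal $\Delta=\PP^n$. Let $x_{0,g},\ldots,x_{n,g}$ be the coordinates on the factor indexed by $g$, and $x_0,\ldots,x_n$ those on $\Delta$. Write $\cO(N)$ for $\cO(N,\ldots,N)$, with its natural action of $P$. Put
\[
\nu_i=\prod_{g\in P}x_{i,g}\in H^0(\mathbb X,\cO(1))^P,\qquad\Tr(h)=\sum_{g\in P}g(h).
\]
Over any ring, the restriction $H^0(\mathbb X,\cO(N))\to H^0(\PP^n,\cO(qN))$ is surjective, as one sees on monomials. We have $\nu_i|_\Delta=x_i^q$ and $\Tr(h)|_\Delta=q\cdot h|_\Delta$.

Cutting by invariant forms is familiar from the Godeaux--Serre construction \cite{Ser}. There one avoids the points with nontrivial stabilizer, whereas we need smoothness at such points.

\begin{lem}\label{lem:bertini}
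Let $N\ge2q$. Over $\overline\F_p$, there exist $h_0,\ldots,h_n\in H^0(\mathbb X,\cO(N))$ with $h_0|_\Delta=0$ and $h_i|_\Delta=x_0^{qN-1}x_i$ for $i\ge1$, such that the sections $s_i=\nu_i^N+\Tr(h_i)$ have the following property. For $\Sigma=\{1,\ldots,n\}$ and for $\Sigma=\{0,\ldots,n\}$, the differentials of the $s_i$, $i\in\Sigma$, are linearly independent at every common zero of these sections.
\end{lem}

\begin{proof}
The tuples $(h_i)$ with the prescribed restrictions form an affine space $\mathcal A$. Fix $\Sigma$ and put $r=|\Sigma|$. Call a closed point $y\in\mathbb X$ \emph{bad} for $(h_i)$ if the $s_i$, $i\in\Sigma$, vanish at $y$ and have dependent differentials there. We show that a general tuple has no bad point.

\emph{Points of $\Delta$.} We have $s_i|_\Delta=x_i^{qN}$. So a common zero exists only for $\Sigma=\{1,\ldots,n\}$, and it is the origin in the coordinates $w_{i,g}=x_{i,g}/x_{0,g}$. Let $\sum_{k,g}c_{k,g}w_{k,g}$ be the linear part of $h_i/\nu_0^N$. The condition on $h_i|_\Delta$ says that $\sum_gc_{k,g}$ is $1$ for $k=i$ and $0$ otherwise. Hence $s_i/\nu_0^N$ has linear part $\sum_gw_{i,g}$, and the origin is never bad.

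\emph{Jets away from $\Delta$.} Let $y\notin\Delta$, and let $Q\ne P$ be its stabilizer. Trivialize $\cO(1)$ near the orbit of $y$ by the invariant section $\prod_g\lambda(x_{0,g},\ldots,x_{n,g})$, where $\lambda$ is a general linear form.

The diagonal is cut out by sections of the very ample bundle $\cO(1)$. So there is a section of $\cO(1)$ vanishing on $\Delta$ but not at $y$. For each other point of the orbit, take the square of a section vanishing there but not at $y$. Finally, take a section of $\cO(1)$ with an arbitrary $1$-jet at $y$. The product of all these has degree at most $2q$. Hence there is a section $h$ of $\cO(N)$ which vanishes on $\Delta$, has zero $1$-jet at the other points of the orbit, and has any prescribed value $\alpha$ and differential $\omega$ at $y$. At $y$, the section $\Tr(h)$ then has value $|Q|\alpha$ and differential $\sum_{g\in Q}g\omega$.

\emph{Points with $Q=1$.} The affine map sending $(h_i)\in\mathcal A$ to the $1$-jets of the $s_i$ at $y$ is surjective. So being bad at $y$ is a condition of codimension $r+(nq-r+1)$ on $\mathcal A$. This exceeds $\dim\mathbb X=nq$.

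\emph{Points with $1\ne Q\ne P$.} Put $m=nq/|Q|$, so that $m\ge 2n\ge r$. Every trace vanishes at $y$. Thus $y$ can be bad only if $\nu_i(y)=0$ for all $i\in\Sigma$. Inside $\mathbb X^Q=(\PP^n)^{P/Q}$, these equations define a union of loci where $r$ distinct homogeneous coordinates vanish. This union has dimension at most $m-r$.

Since $Q$ permutes the factors of $\mathbb X$ freely, the cotangent space at $y$ is a free $\overline\F_p[Q]$-module of rank $m$. So the image of $\sum_{g\in Q}g$ is the whole space of invariant covectors, which has dimension $m$. The differentials of the $s_i$ lie in this space, and the affine map from $\mathcal A$ to $r$-tuples in this space is surjective. Linear dependence is therefore a condition of codimension $m-r+1$.

For each $Q$, the pairs consisting of a tuple and a bad point with stabilizer $Q$ thus form a variety of dimension less than $\dim\mathcal A$. This proves the lemma.
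\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fixed}]
Apply Lemma \ref{lem:equations} to $S'=\Spec A$. Fix a prime $\ell\ne p$ and a large multiple $N$ of $\ell$, at least $2q$ and at least the degrees of all $f_i$ and $b_i$. Some power of $w_i^q$ lies in $pB$. By the Cayley--Hamilton theorem, for $N$ large there are monic polynomials $m_i\in R[x]$ of degree $N$ with $m_i\equiv x^N\pmod p$ and $m_i(w_i^q)=0$ in $B$. Let $F_i(x_0,\ldots,x_n)$ be the homogenization of $m_i(x_i)+f_i$ in degree $N$. Then $F_i\equiv x_i^N\pmod p$.

The sections $h_i$ of Lemma \ref{lem:bertini} are defined over a finite field. Choose a finite \'etale $\Z_{(p)}$-algebra $\Lambda$ such that $\Lambda/p\Lambda$ is this field. Put $R'=R\otimes_{\Z_{(p)}}\Lambda$. It is finite \'etale over $R$ and satisfies (R1). Since restriction to $\Delta$ is surjective and $b_i\equiv0\pmod p$, we can lift the $h_i$ to sections $\tilde h_i$ over $R'$ such that, in the coordinates $w_i=x_i/x_0$,
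\[
\tilde h_i|_\Delta=x_0^{qN}\,(w_i+b_i(w))\qquad(1\le i\le n).
\]
Define $P$-invariant sections
\[
\tilde s_0=\nu_0^N+\Tr(\tilde h_0),\qquad\tilde s_i=F_i(\nu_0,\ldots,\nu_n)+\Tr(\tilde h_i)\quad(1\le i\le n).
\]
They reduce to the $s_i$ modulo $p$. Let $Y\subset\mathbb X_{R'}$ be the zero scheme of $\tilde s_1,\ldots,\tilde s_n$.

By properness and (R1), a closed subset of $\mathbb X_{R'}$ which misses the locus $p=0$ is empty. Apply this to the loci where the Jacobian criterion fails. We find that $Y$ is smooth of relative dimension $d$ over $R'$, hence over $R$, and that $\tilde s_0$ cuts out a smooth relative divisor on $Y$.

In the same way, $Y^P=Y\cap\Delta$ misses both $\tilde s_0=0$ and $x_0=0$. So $Y^P$ is proper and affine, hence finite over $R$. Its equations are
\[
m_i(w_i^q)+f_i(w^q)+q\,(w_i+b_i(w))=0\qquad(1\le i\le n).
\]
By (\ref{eq:special}), it contains $\Spec(B\otimes_RR')$ as a closed subscheme.

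Since $q$ is invertible on $S$, the fixed scheme $Z$ is smooth over $S$ \cite[Proposition 3.4]{Edi}. So it is finite \'etale. Its closed subscheme $\Spec(B\otimes_RR')[\frac1p]$ is finite locally free over $S$, hence \'etale, hence open in $Z$. It maps onto $S'$, which proves (i).

At a geometric point of $Z$, the tangent space of $\mathbb X$ is the sum of $n$ regular representations. The normal space of $Y$ is the sum of $n$ trivial representations. This proves (ii). For (iii), take the cover defined by an $\ell$-th root of $\tilde s_0$ in $\cO(N/\ell)$, and note that $P$ acts trivially on $\cO(N/\ell)|_\Delta$.
\end{proof}

\begin{rem}\label{rem:constant}
Each coefficient of $\tilde s_i$ is an element of $\Lambda$ plus an element of $pR'$. Write the latter in a basis of $\Lambda$, with coordinates $pa_k$, $a_k\in R$. Treating the $a_k$ as variables shows that $Y_{\widehat R}$ and $Y'_{\widehat R}$ are base changes of smooth projective schemes over $\Z_p\langle a_1,\ldots,a_m\rangle$. In particular, both families are constant modulo $p$.
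\end{rem}

We now find $Z$ in cohomology. Let $f:Y_S\to S$ and $g:Z\to S$ be the structure maps. As $\ell\neq p$, the trace gives a $P$-equivariant splitting
\[
\rho_*\F_p=\F_p\oplus\cN
\]
on $Y_S$. The sheaf $\cN$ is lisse of rank $\ell-1$ near $Z$, and $P$ acts trivially on $\cN|_Z$.

\begin{prop}\label{prop:smith}
Let $\cF$ be $\F_p$ or $\cN$. There is a bounded complex $\mathsf W$ of finite free $\F_p[P]$-modules such that $g_*(\cF|_Z)[-2d]$ is a direct summand of $\Hom_P(\mathsf W,\mathrm Rf_*\cF)$ in $D(S,\F_p)$.
\end{prop}

\begin{proof}
Put $\mathcal V=g_*(\cF|_Z)$ and let $\iota:Z\to Y_S$ be the inclusion. Relative purity for smooth pairs \cite[XVI, \S3]{SGA4} gives $\mathrm R\iota^!\cF=\cF|_Z(-d)[-2d]$, compatibly with base change. The Tate twist is trivial because $p-1$ divides $d$. The $p$-group $P$ acts trivially on the rank one sheaf $\mathrm R^{2d}\iota^!\F_p$. So the maps $\iota_*\mathrm R\iota^!\cF\to\cF\to\iota_*\iota^*\cF$ give
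\begin{equation}\label{eq:gysin}
\mathcal V[-2d]\to\mathrm Rf_*\cF\to\mathcal V
\end{equation}
in $D(S,\F_p[P])$, with trivial action on $\mathcal V$.

On the stalk at a geometric point $\bar s$, the composite is diagonal with respect to the points $z\in Z_{\bar s}$. Its entry at $z$ depends only on the strict henselization of $Y_{\bar s}$ at $z$. We are in characteristic $0$, so this is equivariantly isomorphic to the strict henselization of the tangent space at its origin. By Theorem \ref{thm:fixed}(ii), the entry is therefore multiplication by the Euler class
\[
\epsilon=\prod_{\chi\ne1}c_1(\chi)^n\in H^{2d}(P,\F_p),
\]
which does not depend on $z$ or $\bar s$. The first Chern classes of a basis of the character group generate a polynomial subring of $H^*(P,\F_p)$. Each $c_1(\chi)$ above is a nonzero linear form in this subring, so $\epsilon\ne0$. Choose a linear form $\lambda$ on $H^{2d}(P,\F_p)$ with $\lambda(\epsilon)=1$.

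Let $\mathsf W$ be the part in degrees $[-2d,0]$ of the minimal free resolution of $\F_p$ over $\F_p[P]$, and put $\Phi=\Hom_P(\mathsf W,-)$. By minimality,
\[
\Phi(\mathcal V)=\bigoplus_{k=0}^{2d}\mathcal V\otimes H^k(P,\F_p)[-k].
\]
Consider
\[
\mathcal V[-2d]\to\Phi(\mathcal V[-2d])\to\Phi(\mathrm Rf_*\cF)\to\Phi(\mathcal V)\to\mathcal V[-2d].
\]
The first map is the inclusion of the summand $k=0$, the middle maps come from (\ref{eq:gysin}), and the last is $\lambda$ on the summand $k=2d$. The composite is an endomorphism of a shifted sheaf. On every stalk it equals $\lambda(\epsilon)=1$, so it is the identity.
\end{proof}

\section{Proof of the main theorem}\label{sec:5}

\begin{prop}\label{prop:etale}
The complexes $\mathrm Rf_*\F_p$, where $f:Y_S\to S$ comes from a smooth projective $R$-scheme $Y$, generate $D_\lis(S,\F_p)$ as a thick subcategory.
\end{prop}

\begin{proof}
Let $\mathcal T$ be the thick subcategory that they generate. It contains $\F_p$, and it is closed under tensor products by the K\"unneth formula. It suffices to show that it contains every lisse sheaf $\mathbb L$.

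Choose a finite \'etale surjection $S'\to S$ over which $\mathbb L$ is constant on each member of a finite open and closed partition. By Theorem \ref{thm:fixed} and Proposition \ref{prop:smith}, there is a finite \'etale surjection $h:S''\to S$, factoring through $S'$, such that $\mathcal B=h_*\F_p$ lies in $\mathcal T$. The sheaf $\mathbb L\otimes\mathcal B=h_*h^*\mathbb L$ is a summand of a finite sum of copies of $\mathcal B$, so it lies in $\mathcal T$. So does $\mathcal Q=\mathcal B/\F_p$.

Let $\eta:\mathcal Q[-1]\to\F_p$ be the connecting map, whose cone is $\mathcal B$. The cone of
\[
1\otimes\eta^{\otimes m}:\mathbb L\otimes\mathcal Q^{\otimes m}[-m]\to\mathbb L
\]
is an iterated extension of the objects $\mathbb L\otimes\mathcal B\otimes\mathcal Q^{\otimes k}[-k]$ for $0\le k<m$. Hence it lies in $\mathcal T$.

The cover $h$ descends to a finitely generated $\Z[\frac1p]$-subalgebra of $R[\frac1p]$. If $p=2$, we may assume by (R3) that $-1$ is a sum of squares in this subalgebra. Its spectrum then has finite $p$-cohomological dimension \cite[X, 6.2]{SGA4}. So the class $\eta^{\otimes m}\in H^m(S,(\mathcal Q^\vee)^{\otimes m})$ is zero for large $m$. For such $m$, the sheaf $\mathbb L$ is a direct summand of the cone above.
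\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
An $F$-gauge $\cE$ killed by $p^k$ is a direct summand of the cone $\cE/p^k$, which is an iterated extension of copies of $\cE/p$. The forgetful functor from $\mathcal P$ to perfect $F$-gauges is exact, and it sends $\cH_1(Y)$ to the cone of $p$ on $\cH(Y)$. So it suffices to show that the thick subcategory $\mathcal C\subset\mathcal P$ generated by the $\cH_1(Y)\{i\}$ is all of $\mathcal P$.

By \cite[Lemma 2.2]{Nee}, it is enough to show that any $\cF\in\mathrm{Ind}(\mathcal P)$ right orthogonal to $\mathcal C$ is zero. By Corollary \ref{cor:kappa},
\[
\RHom(\cE,\cF\otimes\kappa)=\RHom(\cE\otimes\kappa^\vee,\cF)=0\qquad\text{for all }\cE\in\mathcal P.
\]
So $\cF\otimes\kappa=0$, that is, $v_1$ acts invertibly on $\cF$. Extend $T$ to Ind-objects. Passing to the colimit in Proposition \ref{prop:v1}, we obtain
\begin{equation}\label{eq:hom}
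\RHom(\cE,\cF)\cong\RHom(T\cE,T\cF)\qquad\text{for all }\cE\in\mathcal P,
\end{equation}
where the right side is computed in $\mathrm{Ind}(D_\lis(S,\F_p))$.

Taking $\cE=\cH_1(Y)$ shows that $T\cF$ is right orthogonal to every $\mathrm Rf_*\F_p$. By Proposition \ref{prop:etale}, $T\cF=0$. Then (\ref{eq:hom}) gives $\cF=0$.
\end{proof}

\begin{rem}
The proof uses only products of $E$ and of the complete intersections of Section \ref{sec:4}. When $p$ is nilpotent in $R$, the scheme $S$ is empty, and the powers of $E$ alone generate all torsion $F$-gauges.
\end{rem}

\begin{cor}
Suppose that $R$ is $p$-complete. A morphism of perfect $F$-gauges killed by a power of $p$ is an isomorphism if and only if it induces an isomorphism on $\RG(Y^\syn,-\{i\})$ for every smooth projective $R$-scheme $Y$ and every $i\in\Z$.
\end{cor}

\begin{proof}
Suppose that the morphism induces these isomorphisms, and let $\cE$ be its cone. The projection formula gives $\RG(X^\syn,\cE\otimes\cH(Y)\{i\})=0$ for all $Y$ and $i$. Applying Theorem \ref{thm:main} to $\cE^\vee$, we get $\RG(X^\syn,\cE\otimes\cE^\vee)=0$. So the identity of $\cE$ is zero.
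\end{proof}

\section{Crystalline lifts}\label{sec:6}

We now prove Theorem \ref{thm:lift}. Only Section \ref{sec:4} is used, so we assume only that (R1) holds and that $S$ is connected.

\begin{thm}\label{thm:faithful}
For every $\sigma\neq1$ in $\GR$, there is a smooth projective $R$-scheme $Y'$ such that $\sigma$ acts nontrivially on $H^*_{\text{\'et}}(Y'_{\bar s},\Q_p)$.
\end{thm}

\begin{proof}
Choose a finite \'etale cover $S'\to S$ such that $\sigma$ moves a point of $S'_{\bar s}$, and apply Theorem \ref{thm:fixed}. Then $\sigma$ moves a point of $Z_{\bar s}$. So it acts nontrivially on the stalk of $g_*(\cN|_Z)$.

The sheaf $\cN$ on $Y_{\bar s}$ is the extension by zero of a lisse sheaf on the complement of the branch divisor. This complement is smooth and affine of dimension $d$. By Artin vanishing and duality, $H^k(Y_{\bar s},\cN)=0$ for $k<d$. The space $H^*(Y_{\bar s},\cN)$ is the orthogonal complement of $H^*(Y_{\bar s},\F_p)$ for the Poincar\'e pairing of $Y'_{\bar s}$, so it is self-dual. Hence it also vanishes in degrees $k>d$.

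Let $\mathsf M$ be the kernel of the trace $H^d(Y'_{\bar s},\Z_p)\to H^d(Y_{\bar s},\Z_p)$. By the vanishing just proved, $\mathsf M$ is free over $\Z_p$ and $\mathsf M/p\mathsf M=H^d(Y_{\bar s},\cN)$. Proposition \ref{prop:smith} now shows that the stalk of $g_*(\cN|_Z)$ is a subquotient, as a $\GR$-module, of a finite sum of copies of $\mathsf M/p\mathsf M$. So $\sigma$ acts nontrivially on $\mathsf M$, which embeds in $H^d(Y'_{\bar s},\Q_p)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lift}]
Consider the functions $\gamma\mapsto\lambda(\gamma v)$ on $\GR$, where $Y$ is smooth and projective over $R$, $v\in H^*(Y_{\bar s},\Q_p)$, and $\lambda$ is a linear form on this space. Taking disjoint unions and products of the schemes $Y$ shows that these functions form a $\Q_p$-subalgebra of the continuous functions on $\GR$. It contains the constants, and it separates points by Theorem \ref{thm:faithful}. By Kaplansky's Stone--Weierstrass theorem \cite{Kap}, it is dense for the supremum norm.

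The module $V$ is a quotient of a finite sum of copies of $(\Z/p^k)[\GR/U]$, for some $k\geq1$ and some open normal subgroup $U$. So we may assume $V=(\Z/p^k)[\GR/U]$. Choose $Y$, $v$ and $\lambda$ such that $\gamma\mapsto\lambda(\gamma v)$ takes values in $\Z_p$ and is congruent modulo $p^k$ to the characteristic function of $U$.

The submodule $\mathsf L=\Z_p[\GR]v$ lies in a stable lattice, so it is finitely generated. Send $v'\in\mathsf L$ to the function $\gamma\mapsto\lambda(\gamma v')\bmod p^k$. This map is equivariant for right translation of functions. Its image is spanned by the characteristic functions of the cosets of $U$, and so is isomorphic to $V$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cris}]
For $Y$ smooth and projective over such a ring $R$, the representation $H^*(Y_{\bar s},\Q_p)$ is crystalline by the relative crystalline comparison theorem \cite{GR}. So are its subrepresentations. The assertion now follows from Theorem \ref{thm:lift}.
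\end{proof}

Taking $R=\cO_F\otimes\Z_{(p)}$ in Theorem \ref{thm:lift} gives a global statement, with no condition on $p$, on the field, or on the action of complex conjugation.

\begin{cor}
Let $F$ be a number field. Every finite continuous $\mathrm{Gal}(\overline F/F)$-module of $p$-power order is a quotient of a lattice in a subrepresentation of $H^*_{\text{\'et}}(Y_{\overline F},\Q_p)$, for some smooth projective $F$-scheme $Y$ with good reduction at all places above $p$.
\end{cor}

\end{document}
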